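\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathscr E}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The parabolic density problem in every dimension]{The density problem in the parabolic space in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
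We prove that a measure on the parabolic space has a positive and finite $h$-density almost everywhere if and only if $h$ is an integer and the measure is $h$-rectifiable. This holds in every dimension and for all the norms $(|x|^p+|t|^{p/2})^{1/p}$ with $1\le p<\infty$. Merlo, Mourgoglou and Puliatti proved it in codimension $1$ for $p=4$, and showed that it fails for $p=\infty$. Our proof needs no classification of uniform measures. We also show that the theorem does not extend to the Heisenberg groups: for $3\le h\le n+1$ there is a measure on $\HH^n$ with $h$-density whose tangents are flat but almost nowhere unique.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rectifiable measure can be recognised from the mass it gives to small balls. The \emph{density problem} asks for the structure of those Radon measures $\phi$ which satisfy
\begin{equation}\label{density}
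0<\lim_{r\to0}\frac{\phi(B(z,r))}{r^h}<\infty\qquad\text{for $\phi$-almost every }z.
\end{equation}
In Euclidean spaces the work of Besicovitch, Marstrand and Mattila was completed by D.~Preiss \cite{Pre}; see also \cite{DeL,Mat95}.

\begin{thmx}\label{preiss}
Let $h>0$. A non-zero Radon measure $\phi$ on $\R^n$ satisfies \eqref{density} if and only if $h$ is an integer, $\phi\ll\mathcal H^h$, and $\phi$ is concentrated on countably many Lipschitz images of $\R^h$.
\end{thmx}

Much less is known for other metrics. In the Heisenberg group $\HH^n$ with the Koranyi distance, V.~Chousionis and J.~Tyson \cite{CT} showed that \eqref{density} forces $h$ to be an integer. A.~Merlo \cite{Mer22,Mer23} proved the analogue of Theorem \ref{preiss} in codimension $1$, and the remaining dimensions of $\HH^1$ are covered by \cite{CMT,AM2}.

This paper is mainly concerned with the \emph{parabolic space} $\PP^n=\R^n\times\R$, endowed with one of the norms
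\begin{equation}\label{norm}
\|z\|=\|z\|_p:=\bigl(|z_H|^p+|z_T|^{p/2}\bigr)^{1/p},\qquad z=(z_H,z_T),\quad 1\le p<\infty .
\end{equation}
The value $p=1$ is customary in the theory of parabolic equations, $p=2$ is used in P.~Mattila's theory of parabolic rectifiability \cite{Mat22}, and $p=4$ gives the Koranyi norm. A.~Merlo, M.~Mourgoglou and C.~Puliatti \cite[Theorem 1.1]{MMP} solved the density problem in $\PP^n$ for $h=n+1$ and $p=4$. The recent survey \cite[Theorem 3.6]{Mat26} records the density characterisation only for $h=n+1$, and singles it out as the one statement which might depend on the choice of the norm. We remove both restrictions. The terminology is explained in Section \ref{sec:prel}.

\begin{theorem}\label{main}
Let $n\ge1$, $1\le p<\infty$ and $h>0$, and let $\phi$ be a non-zero Radon measure on $(\PP^n,\|\cdot\|_p)$. The following are equivalent:
\begin{itemize}
\item[(i)] $h\in\{1,\dots,n+2\}$ and $\phi$ is $\mathscr P_h$-rectifiable.
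\item[(ii)] $h\in\{1,\dots,n+2\}$, $\phi\ll\mathcal H^h$ and, for every $\eta>0$, $\phi$ is concentrated on countably many $h$-dimensional $\eta$-graphs.
\item[(iii)] $\phi$ satisfies \eqref{density}.
\end{itemize}
\end{theorem}

The covering property in (ii) is Mattila's \emph{LG-rectifiability}. It does not depend on $p$, so neither does the class of measures with density. The range of $p$ is optimal, since by \cite[Theorem 1.2]{MMP} the implication (iii)$\Rightarrow$(i) is false for $p=\infty$ and $h=2$.

With the Koranyi norm, $\PP^n$ is a subgroup of $\HH^n$. One would therefore like to extend Theorem \ref{main} to all dimensions in $\HH^n$. This is impossible.

\begin{theorem}\label{heis}
Let $3\le h\le n+1$ be an integer and endow $\HH^n$ with the Koranyi distance. There is a non-zero Radon measure $\phi$ on $\HH^n$ such that, at $\phi$-almost every point, the $h$-density exists and equals $1$, all the tangent measures are flat, and infinitely many distinct subgroups occur as their supports. In particular, no non-zero restriction of $\phi$ is $\mathscr P_h$-rectifiable.
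\end{theorem}

Thus the Marstrand--Mattila criterion, according to which flat tangents are unique, also fails in $\HH^n$ for $n\geq2$. It is known to hold in codimension $1$ \cite{Mer23} and for tangents with a normal complement \cite{AM2}. We do not treat the other dimensions of $\HH^n$, and we do not decide whether \eqref{density} implies there that the tangents are flat.

We now describe the proof of Theorem \ref{main}. Tangents of a measure with density are uniform measures. The arguments of \cite{Pre,Mer22,MMP} show, by means of moment expansions, that flat measures are separated from all other uniform measures, and then apply a Marstrand--Mattila criterion. In \cite{MMP} the separation rests on an analysis of quadric hypersurfaces, which is specific to codimension $1$. We use neither of these two steps. We show instead that a single flat blowup at a single point already produces a graph of positive measure.

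\begin{theorem}\label{criterion}
Let $\phi$ be a Radon measure on $\PP^n$ and let $E$ be a compact set on which $r^{-h}\phi(B(z,r))\to1$ uniformly as $r\to0$. Suppose that $z_0\in E$, that $\phi(B(z_0,r)\setminus E)=o(r^h)$, and that $\LL_W\in\Tan_h(\phi,z_0)$ for some $W\in\Gr(h)$. Then for every $\eta>0$ the set $E$ contains an $\eta$-graph over $W$ of positive $\phi$-measure.
\end{theorem}

The mechanism is conservation of mass under the projection $P$ onto $W$. Since $P$ shortens distances, the projection of a uniform measure has averages at least $1$ around the points of its support, with a surplus which measures the deviation from $W$. The support may have holes, and these create a deficit. The core of the paper, Proposition \ref{key}, says that near a flat measure the deficit is negligible compared with the surplus. Hence every ball where flatness is first lost carries a definite amount of extra projected mass. At the initial scale there is almost no extra mass, so such balls are rare.

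Counting mass along projections goes back to the Marstrand--Mattila theorem, and our stopping time argument is of the kind developed by David and Semmes \cite{DS}. The closest work to Section \ref{sec:proj} is A.~Pigati's recent simplification \cite{Pig} of the proof of Theorem \ref{preiss}. He also bounds averages of the projected measure from below and interpolates across the holes, in order to prove that a Euclidean uniform measure with a flat blowdown is flat. The rest of his argument relies on the heat semigroup and on the Euclidean quadric identity, which we do not use. Theorem \ref{main}, applied to measures on $\R^n\times\{0\}$, contains Theorem \ref{preiss}, and the latter is not used in the proof.

\subsection*{Structure of the paper}
\textit{Section \ref{sec:prel}} fixes the notation and lists the standard facts we need. In \textit{Section \ref{sec:mar}} we show that $h$ is an integer and that flat tangents exist. \textit{Section \ref{sec:proj}} contains the estimate for projections of uniform measures. We prove Theorem \ref{criterion} in \textit{Section \ref{sec:crit}} and Theorem \ref{main} in \textit{Section \ref{sec:main}}. The measure of Theorem \ref{heis} is constructed in \textit{Appendix \ref{sec:heis}}.

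\section{Preliminaries and notation}\label{sec:prel}

\subsection{Planes, graphs, and flat measures}
We fix $p\in[1,\infty)$. The norm \eqref{norm} induces a translation-invariant distance, which is homogeneous under the dilations $\delta_r(z)=(rz_H,r^2z_T)$. Closed and open balls are denoted by $B(z,r)$ and $U(z,r)$, and $\mathcal H^h$ is the Hausdorff measure of this distance. Unless otherwise indicated, the constants $c,C>0$ depend only on $n$, $p$ and $h$.

A homogeneous subgroup of $\PP^n$ is either \emph{horizontal}, $W=V\times\{0\}$, or \emph{vertical}, $W=V\times\R$, where $V\subseteq\R^n$ is a linear subspace. If $k=\dim V$, its Hausdorff dimension is $k$ in the first case and $k+2$ in the second. The compact family of those of dimension $h$ is $\Gr(h)$. For $W\in\Gr(h)$ we let $\LL_W$ be the Haar measure of $W$ with $\LL_W(B(0,r))=r^h$. Its positive multiples are called \emph{flat}.

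Let $P=P_W$ be the orthogonal projection onto $W$ and let $P^\perp=\mathrm{id}-P$. Both maps commute with dilations and are $1$-Lipschitz. For $u\in W$ we write
\[
D(u,r):=B(u,r)\cap W,\qquad T(u,r):=P^{-1}(D(u,r)).
\]
An \emph{$\eta$-graph over $W$} is a closed set $\Gamma$ such that $\|P^\perp(z-y)\|\le\eta\|P(z-y)\|$ for all $z,y\in\Gamma$.

\subsection{Measures with density and their blowups}
The lower and upper limits of $r^{-h}\phi(B(z,r))$ as $r\to0$ are denoted by $\Theta^h_*(\phi,z)$ and $\Theta^{h,*}(\phi,z)$. We put $\phi_{z,r}(A):=r^{-h}\phi(z+\delta_rA)$, and $\Tan_h(\phi,z)$ is the set of weak limits of $\phi_{z,r_i}$ with $r_i\to0$. A non-zero Radon measure $\mu$ is \emph{$h$-uniform} if $\mu(B(z,r))=r^h$ for all $z\in\supp\mu$ and $r>0$.

\begin{definition}[see \cite{AM1,MMP}]
A Radon measure $\phi$ is \emph{$\mathscr P_h$-rectifiable} if for $\phi$-almost every $z$ we have
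\begin{equation}\label{dens2}
0<\Theta^h_*(\phi,z)\le\Theta^{h,*}(\phi,z)<\infty
\end{equation}
and there is $W(z)\in\Gr(h)$ such that every element of $\Tan_h(\phi,z)$ is a multiple of $\LL_{W(z)}$.
\end{definition}

The same definitions are used in $\HH^n$, with left translations. The following facts are standard, and hold in both spaces. See \cite[2.10.19]{Fed} for (a), and \cite[\S3.4]{HKST}, \cite{Mat05}, \cite[\S2.4]{MMP} for the others.

\begin{proposition}\label{standard}
Let $\phi$ be a Radon measure.
\begin{itemize}
\item[(a)] If $A$ is a Borel set, then $\phi(B(z,r)\setminus A)=o(r^h)$ for $\mathcal H^h$-almost every $z\in A$. If $\Theta^{h,*}(\phi,\cdot)<\infty$ $\phi$-almost everywhere, then $\phi\ll\mathcal H^h$.
\end{itemize}
Assume in addition that \eqref{dens2} holds $\phi$-almost everywhere.
\begin{itemize}
\item[(b)] The Vitali covering and Lebesgue differentiation theorems hold for $\phi$. In particular, if $0\le g\in L^1_{\rm loc}(\phi)$, then at $\phi$-almost every $z$ the densities and tangents of $g\phi$ are those of $\phi$ multiplied by $g(z)$.
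\item[(c)] For $\phi$-almost every $z$, the set $\Tan_h(\phi,z)$ is non-empty and weakly closed, and it contains $\mu_{y,r}$ whenever it contains $\mu$, $y\in\supp\mu$ and $r>0$.
\item[(d)] If $\phi$ satisfies \eqref{density}, then for $\phi$-almost every $z$ each element of $\Tan_h(\phi,z)$ is the density at $z$ times an $h$-uniform measure whose support contains $0$.
\end{itemize}
\end{proposition}

\subsection{Basic properties of uniform measures}

\begin{lemma}\label{unif}
\begin{itemize}
\item[(a)] Suppose that the supports of the Radon measures $\sigma_j$ meet a fixed ball, and that $\sigma_j(B(z,s))-s^h\to0$ uniformly for $z\in\supp\sigma_j$ and $s>0$ in bounded sets. Then a subsequence converges weakly to an $h$-uniform measure, and the supports converge in the Kuratowski sense.
\item[(b)] If $\mu$ is $h$-uniform and $\mu'$ is $h'$-uniform with the same support, then $\mu=\mu'$.
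\item[(c)] If $\mu$ is $h$-uniform, $W\in\Gr(h)$, $z\in\supp\mu$ and $\supp\mu\cap U(z,R)\subseteq W$, then $\mu=\LL_W$ on $U(z,R)$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) the measures are locally uniformly bounded, so a subsequence converges to some $\mu$. The lower bound on the mass of balls shows that limits of points of $\supp\sigma_j$ lie in $\supp\mu$. Conversely, each $y\in\supp\mu$ is a limit of points $y_j\in\supp\sigma_j$, and comparing $B(y,s)$ with $B(y_j,s\pm\ve)$ gives $\mu(B(y,s))=s^h$. Item (b) is the uniqueness of uniformly distributed measures \cite[Theorem 3.4]{Mat95}. In (c), the Vitali covering theorem for $\mu$ gives $\mu\le\LL_W$ on $U(z,R)$, and both measures give this ball the mass $R^h$.
\end{proof}

\section{Marstrand's theorem and the existence of flat tangents}\label{sec:mar}

For the Koranyi norm the supports of uniform measures are analytic varieties \cite{CT}. The norms \eqref{norm} are in general not smooth, so we adapt Marstrand's touching point argument (see \cite[Chapter 14]{Mat95}), together with an invariance principle due to Bony \cite{Bony}.

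\begin{proposition}\label{marstrand}
Let $h>0$. Let $\mathcal C$ be a non-empty weakly closed family of $h$-uniform measures, such that $\mu_{y,r}\in\mathcal C$ whenever $\mu\in\mathcal C$, $y\in\supp\mu$ and $r>0$. Then $h\in\{1,\dots,n+2\}$ and $\LL_W\in\mathcal C$ for some $W\in\Gr(h)$.
\end{proposition}

\begin{proof}
Let $W=V\times\{0\}$ or $W=V\times\R$ be a homogeneous subgroup of least linear dimension which supports an element of $\mathcal C$. Let $\mathcal C_W$ be the family of the elements supported in $W$. It contains all the tangents of its members at points of their supports. No member of $\mathcal C_W$ charges a coset of a proper homogeneous subgroup $W'\subset W$. Otherwise, by Proposition \ref{standard}(b), one of its tangents would be supported in $W'$. Fix $\mu\in\mathcal C_W$ and put $S=\supp\mu$.

\emph{We claim that $S$ is invariant under translations by $V\times\{0\}$.} Suppose not, and let $\varrho$ be the Euclidean distance from $S$. There is $z\in W$ with a Euclidean nearest point $y\in S$ such that $e:=y_H-z_H\ne0$. Indeed, otherwise $\varrho(z+(\xi,0))^2\le\varrho(z)^2+|\xi|^2$ for all $z\in W$ and $\xi\in V$. Dividing $\xi$ into $i$ equal steps and letting $i\to\infty$, we would find that $\varrho$ is invariant.

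Every $\zeta\in S-y$ satisfies $2\langle\zeta,y-z\rangle+|\zeta|^2\ge0$, with the Euclidean product of $\R^{n+1}$. So any $\mu'\in\Tan_h(\mu,y)$ is supported in $\{\zeta:\langle\zeta_H,e\rangle\ge0\}$. Since $\mu'$ does not charge the boundary of this half-space, the vector
\[
b:=\int|\zeta_H|^{p-2}\zeta_H\,e^{-\|\zeta\|^p}\,d\mu'(\zeta)\in V
\]
satisfies $\langle b,e\rangle>0$. The function $F(w):=\int e^{-\|w-\zeta\|^p}d\mu'(\zeta)$ is constant on $\supp\mu'$. Let $\mu''\in\Tan_h(\mu',0)$ and $w\in\supp\mu''$, and take $r_i\to0$ and $w_i\in\supp\mu'$ with $\delta_{1/r_i}w_i\to w$. For $\mu'$-almost every $\zeta$ we have $\zeta_H\neq0$ and, if $W$ is vertical, $\zeta_T\ne0$. For such $\zeta$ the integrand of $F$ is smooth on $W$ near $0$. Moreover
\[
\bigl|e^{-\|w_i-\zeta\|^p}-e^{-\|\zeta\|^p}\bigr|\le C\|w_i\|e^{-\|\zeta\|}\qquad\text{if }\|w_i\|\le1.
\]
By dominated convergence, $0=\lim_i(F(w_i)-F(0))/r_i=p\langle b,w_H\rangle$. Thus $\mu''$ is supported in a proper homogeneous subgroup of $W$. This contradiction proves the claim.

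If $W$ is horizontal, it follows that $S=W$. If $W$ is vertical, then $S=V\times S'$, and Lemma \ref{unif}(b) shows that $\mu$ is invariant under $V\times\{0\}$. So $\mu$ is the product of the Lebesgue measure of $V$ and of a measure $\sigma$ on $\R$, which has no atoms. For $t\in S'$ and $\lambda>0$ we integrate $e^{-\lambda\|\cdot-(0,t)\|^p}$ against $\mu$ and get
\[
\int e^{-\lambda|t'-t|^{p/2}}d\sigma(t')=c\lambda^{-(h-k)/p}.
\]
Letting $\lambda\to\infty$ shows that $h>k$. By uniqueness of Laplace transforms, $\sigma([t-s,t+s])=c's^{(h-k)/2}$ for all $s>0$. If $S'\ne\R$, then after a translation and a reflection $0\in S'$ and $S'\cap(-g,0)=\varnothing$ for some $g>0$. There is $t\in S'\cap(0,g/2)$, and $\sigma([0,2t])$ equals both $c't^{(h-k)/2}$ and $c'(2t)^{(h-k)/2}$, which is absurd.

Hence $S=W$ in both cases. By Lemma \ref{unif}(b), $\mu=\LL_W$ and $W\in\Gr(h)$.
\end{proof}

\section{Projections of uniform measures}\label{sec:proj}

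In this section and the next we fix $W\in\Gr(h)$, with horizontal part $V$ of dimension $k$, and we write $\LL=\LL_W$. Convolutions are taken in $W$, and $C^N$-norms refer to Euclidean derivatives.

\begin{definition}
Let $\Delta(z):=\|z\|^p-\|Pz\|^p\ge0$. The \emph{excess} of a measure $\sigma$ is
\[
\EE_\sigma(u,r):=r^{-2h-p}\iint_{T(u,r)\times T(u,r)}\Delta(z-y)\,d\sigma(z)\,d\sigma(y).
\]
\end{definition}

Put $q:=\max\{2,p\}$. For $x\in V$ and $x'\perp V$, the quantity $(|x|^2+|x'|^2)^{p/2}-|x|^p$ increases with $|x'|$. It is at least $|x'|^p$ if $p\ge2$, and at least $\frac p2|x'|^2(|x|^2+|x'|^2)^{p/2-1}$ if $p<2$. When $W$ is horizontal, $\Delta(z)$ also contains the term $|z_T|^{p/2}$. Therefore
\begin{align}
\Delta(z)&\ge c\min\{1,\|P^\perp z\|\}^q&&\text{if }\|Pz\|\le400,\label{gain}\\
\Delta(z)&\ge c\,\frac{\|P^\perp z\|^2}{|(Pz)_H|+\|P^\perp z\|}&&\text{if }p=1.\label{gain1}
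\end{align}
In particular, if $1<R\le200$, $0<\eta\le1$, and $z_1,z_2\in T(0,R-1)$ satisfy $\|P^\perp(z_1-z_2)\|\ge\eta$, then
\begin{equation}\label{height}
\EE_\sigma(0,R)\ge c\,\eta^q\,\sigma(B(z_1,\eta/4))\,\sigma(B(z_2,\eta/4)).
\end{equation}

Let $\mu$ be an $h$-uniform measure whose support meets $T(0,1)$. By \eqref{height} and Lemma \ref{unif}(a),(c), applied after a translation in $\ker P$, as $\EE_\mu(0,100)\to0$ we have
\begin{equation}\label{close}
\diam P^\perp\bigl(\supp\mu\cap T(0,99)\bigr)\to0\qquad\text{and}\qquad P_\#\mu\rightharpoonup\LL\ \text{ on }W\cap U(0,90).
\end{equation}

\begin{proposition}\label{key}
There are $N\in\mathbb N$ and $c_0>0$, depending only on $n$ and $p$, such that for all $A,\ve>0$ there is $\gamma_0>0$ with the following property. Let $\mu$ be an $h$-uniform measure whose support meets $T(0,1)$, with $\EE_\mu(0,100)\le\gamma_0$. Let $\theta\ge0$ be a smooth function on $W$, supported in $D(0,10)$, with $\|\theta\|_{C^N}\le A$. Then
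\begin{equation}\label{key1}
\int\theta\,d(P_\#\mu-\LL)\ge-\ve\,\EE_\mu(0,100).
\end{equation}
If moreover $\theta\ge1$ on $D(0,7)$, then
\begin{equation}\label{key2}
\int\theta\,d(P_\#\mu-\LL)\ge c_0\,\EE_\mu(0,1)-\ve\,\EE_\mu(0,100).
\end{equation}
\end{proposition}

\begin{proof}
Write $\nu=P_\#\mu$, $f=\nu-\LL$ and $G=\EE_\mu(0,100)$. We use small parameters $\ve_1$, $\ve_0$, $\ell_0$, $\gamma_0$, each chosen in terms of the previous ones.

\medskip\noindent\textbf{Step 1: stopping cubes.}
Fix orthonormal coordinates on $V$. The dyadic cubes of side $\ell=2^{-i}$ are the lattice translates of $[0,\ell)^k\times[0,\ell^2)$ which tile $W$; the last factor is absent if $W$ is horizontal. A cube $Q$ has centre $u_Q$, side $\ell(Q)$, and diameter at most $\Lambda\ell(Q)$, where $\Lambda=\sqrt n+1$. We call $Q$ \emph{good} if $\nu(Q)>0$ and
\[
\diam P^\perp\bigl(\supp\mu\cap T(u_Q,4\Lambda\ell(Q))\bigr)\le\ve_0\ell(Q).
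\]
Let $\ve_1<1/2$. If $\ve_0$ is small enough, then whenever $Q$ is a good cube or a child of one,
\begin{equation}\label{weak}
\Bigl|\int_QF\,df\Bigr|\le\ve_1\LL(Q)
\end{equation}
for every function $F$ which, once $Q$ is rescaled to the unit cube, is bounded by $1$ and has Euclidean Lipschitz constant at most $1$. Indeed, rescale and translate the good cube and let $\ve_0\to0$. By Lemma \ref{unif}(a),(c), the projected measures converge to $\LL$ in a neighbourhood of its closure, and $\LL$ does not charge boundaries of cubes. In particular $\frac12\LL(Q)\le\nu(Q)\le2\LL(Q)$ for these cubes.

Let $\ell_0<1/(20\Lambda)$ be dyadic. By \eqref{close}, if $\gamma_0$ is small then all the cubes of side $\ell_0$ which meet $D(0,60)$ are good. Start from those which meet $D(0,50)$, fix a large integer $J$, and keep subdividing every good cube of side larger than $2^{-J}$. We end with a finite disjoint family $\mathcal F$ covering $D(0,50)$. Each of its cubes is a child of a good cube, and its good cubes have side $2^{-J}$.

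\medskip\noindent\textbf{Step 2: the stopping cubes are controlled by the excess.}
Let $\kappa=1$ if $k=1$, and $\kappa=2$ otherwise. We claim that, if $\ell_0$ is small enough,
\begin{equation}\label{packing}
\sum_{Q\in\mathcal F}\LL(Q)\ell(Q)^{p+\kappa}\le\ve_1G+C2^{-J}.
\end{equation}
The good cubes contribute at most $C2^{-J}$. Let $Q\in\mathcal F$ not be good, and put $\ell=\ell(Q)$ and $T_Q=T(u_Q,5\Lambda\ell)$. Since $\nu(Q)>0$, there are $z_1,z_2\in\supp\mu\cap T(u_Q,4\Lambda\ell)$ with $\|P^\perp(z_1-z_2)\|>\ve_0\ell$. For every $y$, the inequality $\|P^\perp(z-y)\|\ge\ve_0\ell/4$ then holds for all $z$ in one of the two balls $B(z_i,\ve_0\ell/4)\subseteq T_Q$. By \eqref{gain},
\[
I_Q:=\int_{T(0,100)}\int_{T_Q}\Delta(z-y)\,d\mu(z)\,d\mu(y)\ge c(\ve_0)\,\ell^{h+q}.
\]
We have $p+\kappa>q$ unless $p=k=1$. In that case we use \eqref{gain1} instead. Since $\nu(Q')\ge\LL(Q')/2$ for the cubes $Q'$ of side $\ell_0$ which meet $D(u_Q,1)$, we obtain
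\[
I_Q\ge c(\ve_0)\,\ell^{h+2}\int_{D(0,60)}\frac{d\nu(v)}{|(u_Q-v)_H|+\ell_0}\ge c(\ve_0)\,\ell^{h+2}\log(1/\ell_0).
\]
So in all cases $\ell^{h+p+\kappa}\le C(\ve_0)\,\omega(\ell_0)\,I_Q$, where $\omega(\ell_0)\to0$ as $\ell_0\to0$.

Among the cubes of $\mathcal F$ which are not good, select, in order of decreasing side, a maximal subfamily $\mathcal F^*$ whose cylinders $T_{Q^*}$ are disjoint. Each $Q\in\mathcal F$ which is not good lies in $D(u_{Q^*},15\Lambda\ell(Q^*))$ for some $Q^*\in\mathcal F^*$ with $\ell(Q^*)\ge\ell(Q)$. Hence these cubes contribute at most
\[
C\sum_{Q^*\in\mathcal F^*}\ell(Q^*)^{h+p+\kappa}\le C(\ve_0)\,\omega(\ell_0)\sum_{Q^*\in\mathcal F^*}I_{Q^*}\le C(\ve_0)\,\omega(\ell_0)\,G,
\]
and \eqref{packing} follows.

\medskip\noindent\textbf{Step 3: averages of the projected measure.}
Fix an integer $m\ge p+3$ and put $L=h+pm$. For $0<s\le4$ let
\[
\varphi_s(z):=c_*s^{-h}\bigl(1-s^{-p}\|z\|^p\bigr)_+^{m+1},\qquad g_s:=\varphi_s*\nu-1,
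\]
where $c_*$ is such that $\int\varphi_s\,d\LL=1$. By uniformity, $\int\varphi_s(z-y)\,d\mu(y)=1$ for $z\in\supp\mu$. For such $z$,
\begin{equation}\label{surplus}
g_s(Pz)=\int\bigl[\varphi_s(P(z-y))-\varphi_s(z-y)\bigr]\,d\mu(y)\ge0 .
\end{equation}
The integrand is at most $Cs^{-h-p}\Delta(z-y)$, and it vanishes unless $y\in T(Pz,s)$. If $s=4$ and $z,y\in\supp\mu\cap T(0,1)$, then $\|z-y\|\le3$ by \eqref{close}, and the integrand is at least $c\,\Delta(z-y)$. Thus
\begin{equation}\label{nuint}
\int_{D(0,31)}g_s\,d\nu\le Cs^{-L}G,\qquad\int_{D(0,1)}g_4\,d\nu\ge c\,\EE_\mu(0,1).
\end{equation}
We want to replace $\nu$ by $\LL$ in these inequalities.

\medskip\noindent\textbf{Step 4: approximation by polynomials.}
Let $e(F,Q)$ be the distance in the supremum norm on $Q$ from $F$ to the polynomials of degree at most $m^2$. This is a seminorm in $F$. For $u\in W$ let $\mathrm d(u):=\min\{|u_H|,|u_T|^{1/2}\}$, where the first entry is omitted if $k=0$ and the second if $W$ is horizontal. Put $w_\ell(u):=(1+\mathrm d(u)/\ell)^{-3}$. The values of $w_\ell$ at points at distance at most $\Lambda\ell$ are comparable. Since $\LL(D(0,200)\cap\{\mathrm d\le\lambda\})\le C\lambda^\kappa$, we also have
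\begin{equation}\label{wint}
\int_{D(0,200)}w_\ell\,d\LL\le C\ell^\kappa .
\end{equation}
We claim that if $\ell=\ell(Q)\le1$, $v\in W$ and $\|u_Q-v\|\le200$, then
\begin{equation}\label{poly}
e(\varphi_s(\cdot-v),Q)\le Cs^{-L}\ell^p\,w_\ell(u_Q-v).
\end{equation}
Write $u_Q-v=(x_0,t_0)$. On $Q-v$, approximate $|x|^p$ by its Taylor polynomial of degree $m-1$ at $x_0$ if $|x_0|\ge2\Lambda\ell$, and by $0$ otherwise. The error is at most $C\ell^p(1+|x_0|/\ell)^{p-m}$. In the same way, $|t|^{p/2}$ is approximated with error at most $C\ell^p(1+|t_0|^{1/2}/\ell)^{p-2m}$. So there is a polynomial $\pi$ of degree less than $m$ which differs from $\|\cdot\|^p$ on $Q-v$ by at most $C\ell^pw_\ell(u_Q-v)$.

Now let $\Pi$ be the Taylor polynomial of degree $m-1$ of $\tau\mapsto c_*s^{-h}(1-s^{-p}\tau)_+^{m+1}$ at $\|u_Q-v\|^p$. Its coefficients are bounded by $Cs^{-L}$. As $\|\cdot\|^p$ oscillates by at most $C\ell$ on $Q-v$, we have there $|\varphi_s-\Pi(\|\cdot\|^p)|\le Cs^{-L}\ell^m$. Also $\ell^m\le C\ell^pw_\ell(u_Q-v)$. The polynomial $\Pi\circ\pi$ therefore gives \eqref{poly}.

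Let $\mathcal F'$ consist of the cubes of $\mathcal F$ which meet $D(0,30)$. On these cubes $g_s$ depends only on the restriction of $\nu$ to $D(0,50)$, so \eqref{poly} yields
\[
\sum_{Q\in\mathcal F'}\LL(Q)e(g_s,Q)\le Cs^{-L}\sum_{Q,Q'\in\mathcal F}\LL(Q)\ell(Q)^p\int_{Q'}w_{\ell(Q)}(u_Q-v)\,d\nu(v).
\]
Consider first the terms with $\ell(Q')\le\ell(Q)$. The integrand is essentially constant on $Q'$ and $\nu(Q')\le2\LL(Q')$. By \eqref{wint}, the sum of these terms over $Q'$ is at most $C\LL(Q)\ell(Q)^{p+\kappa}$. For the other terms, fix $Q'$, $v\in Q'$ and a dyadic $\ell<\ell(Q')$. By \eqref{wint},
\[
\sum_{Q\in\mathcal F,\ \ell(Q)=\ell}\LL(Q)\,\ell^p\,w_\ell(u_Q-v)\le C\ell^{p+\kappa}.
\]
Summing over $\ell$ and integrating in $v$ gives at most $C\LL(Q')\ell(Q')^{p+\kappa}$. By \eqref{packing} we conclude that
\begin{equation}\label{errors}
\sum_{Q\in\mathcal F'}\LL(Q)e(g_s,Q)\le Cs^{-L}(\ve_1G+2^{-J}).
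\end{equation}

\medskip\noindent\textbf{Step 5: from $\nu$ to $\LL$.}
On the unit cube, the supremum and the Lipschitz constant of a polynomial of degree at most $m^2$ are bounded by $C$ times its $L^1$-norm. Let $Q\in\mathcal F'$. We apply \eqref{weak} to the absolute value and to the negative part of a best polynomial approximation of $g_s$ on $Q$, and find
\[
\Bigl|\int_Q|g_s|\,df\Bigr|+\Bigl|\int_Qg_s^-\,df\Bigr|\le C\ve_1\int_Q|g_s|\,d\LL+C\LL(Q)e(g_s,Q).
\]
We take $\ve_1$ so small that $C\ve_1\le1/2$ here. By \eqref{surplus}, $g_s\ge0$ $\nu$-almost everywhere. We sum over $\mathcal F'$, or over the cubes which meet $D(0,1)$, use \eqref{nuint} and \eqref{errors}, and let $J\to\infty$. The result is that, for all $0<s\le4$,
\begin{gather}
\int_{D(0,30)}|g_s|\,d\LL\le Cs^{-L}G,\qquad\int_{D(0,30)}g_s^-\,d\LL\le C\ve_1s^{-L}G,\label{L1}\\
\int_{D(0,2)}|g_4|\,d\LL\ge c\,\EE_\mu(0,1)-C\ve_1G.\label{L2}
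\end{gather}

\medskip\noindent\textbf{Step 6: general test functions.}
Fix an integer $M>L+1$ and let $N=M+1$. For $s\le1$ the operator $\psi\mapsto\psi-\varphi_s*\psi$ has norm at most $2$ on $C^l$, and at most $Cs$ from $C^{l+1}$ to $C^l$, for $l\le M$. Let $\psi$ be smooth and supported in $D(0,20)$. Define $\psi_0=\psi$ and $\psi_{i+1}=\psi_i-\varphi_{2^{-i}}*\psi_i$. These functions are supported in $D(0,22)$. Using the second bound for the last $M$ factors and the first for the others, we get $\|\psi_i\|_\infty\le C2^{i(1-M)}\|\psi\|_{C^M}$. So $\psi=\sum_i\varphi_{2^{-i}}*\psi_i$ uniformly, and by \eqref{L1}
\begin{equation}\label{apriori}
\Bigl|\int\psi\,df\Bigr|=\Bigl|\sum_{i\ge0}\int\psi_i\,g_{2^{-i}}\,d\LL\Bigr|\le C\|\psi\|_{C^M}\,G .
\end{equation}
Let now $\theta\ge0$ be smooth and supported in $D(0,10)$. For $s\le1$, \eqref{L1} and \eqref{apriori} give
\begin{equation}\label{pos}
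\int\theta\,df=\int\theta g_s\,d\LL+\int(\theta-\varphi_s*\theta)\,df\ge-C(\ve_1s^{-L}+s)\|\theta\|_{C^N}\,G .
\end{equation}
Choosing first $s$ and then $\ve_1$ small proves \eqref{key1}.

Finally, fix a smooth $\psi$ with $\mathbf 1_{D(0,2)}\le\psi\le\mathbf 1_{D(0,3)}$. Then $\theta_*:=\varphi_4*\psi$ is smooth and $0\le\theta_*\le\mathbf 1_{D(0,7)}$. By \eqref{L1} and \eqref{L2},
\[
\int\theta_*\,df=\int\psi\,(|g_4|-2g_4^-)\,d\LL\ge c\,\EE_\mu(0,1)-C\ve_1G.
\]
If $\theta\ge1$ on $D(0,7)$, we add to this the inequality \eqref{pos} for $\theta-\theta_*\ge0$ and obtain \eqref{key2}.
\end{proof}

\section{A rectifiability criterion from one flat tangent}\label{sec:crit}

We first pass from uniform to almost uniform measures. We say that a Radon measure $\sigma$ is \emph{$\beta$-regular at $(u,r)$} if
\[
|\sigma(B(z,s))-s^h|\le\beta r^h\qquad\text{for all }z\in\supp\sigma\cap T(u,r/\beta)\text{ and }0<s\le r/\beta .
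\]

\begin{lemma}\label{onescale}
Given $A,\ve>0$ and $\eta\in(0,1)$, there is $\gamma>0$ such that the following holds for all sufficiently small $\beta>0$. Suppose that $\sigma$ is $\beta$-regular at $(u,r)$, that $\supp\sigma$ meets $T(u,r)$, and that $\EE_\sigma(u,200r)\le\gamma$. Then:
\begin{itemize}
\item[(i)] $\diam P^\perp(\supp\sigma\cap T(u,100r))\le\eta r$ and $\sigma(T(u,10r))\le Cr^h$.
\item[(ii)] $\supp\sigma$ meets $T(u,r/2)$.
\item[(iii)] If $\theta\ge0$ is smooth, supported in $D(u,10r)$, and $\|\theta(u+\delta_r\,\cdot)\|_{C^N}\le A$, then $r^{-h}\int\theta\,d(P_\#\sigma-\LL)$ is at least $-\ve\gamma$. If moreover $\theta\ge1$ on $D(u,7r)$, it is at least $c_0\EE_\sigma(u,r)-\ve\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $u=0$, $r=1$ and, after a translation in $\ker P$, that $\supp\sigma$ meets $D(0,1)$. If $\gamma$ and $\beta$ are small, the first part of (i) follows from \eqref{height}. Then $\supp\sigma\cap T(0,10)$ lies in a ball of radius $12$ centred on $\supp\sigma$, which gives the second part.

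Decrease $\gamma$ so that the following holds for the $h$-uniform measures $\mu$ whose support meets $T(0,1)$ and for which $\EE_\mu(0,100)\le2^{2h+p}\gamma$. They satisfy Proposition \ref{key} with $2^{-2h-p-1}\ve$ in place of $\ve$, and they charge the interior of $T(0,1/2)$. The latter is possible by \eqref{close}.

Suppose that (ii) or (iii) fails for measures $\sigma_j$ with $\beta_j\to0$. By Lemma \ref{unif}(a), a subsequence converges to a uniform measure $\mu$, which by lower semicontinuity is of the kind just described. So (ii) holds for large $j$. By (i), the sets $\supp\sigma_j\cap T(0,100)$ are uniformly bounded. Therefore $\limsup_j\EE_{\sigma_j}(0,1)\le\EE_\mu(0,1)$, and $\int\theta\,d(P_\#\sigma_j-P_\#\mu)\to0$ uniformly over the equicontinuous family of admissible $\theta$. Proposition \ref{key} now gives (iii) for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
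We may assume $\eta<1$. The constants $A$ and $\ve$ are fixed below and depend only on $n$ and $p$. Let $\gamma$ be given by Lemma \ref{onescale}, put $K=1000$, and let $\beta<1/K$ be small in terms of $\gamma$.

Choose $s_j\to0$ with $\phi_j:=\phi_{z_0,s_j}\rightharpoonup\LL$, and let $E_j=\delta_{1/s_j}(E-z_0)$. Define
\[
\sigma:=\phi_j\llcorner(B(0,10)\cap E_j),\qquad\tau:=\phi_j\llcorner(B(0,10)\setminus E_j),\qquad f:=P_\#\sigma-\LL .
\]
We always take $j$ large, and $o(1)$ denotes quantities which tend to $0$ as $j\to\infty$ with all the other parameters fixed. By hypothesis $\tau(\PP^n)=o(1)$, and $\phi_j(B(z,s))=(1+o(1))s^h$ uniformly for $z\in E_j$ and $s\le1$. Hence $\sigma\rightharpoonup\LL\llcorner B(0,10)$ and
\begin{equation}\label{thin}
\sup\{\|P^\perp z\|:z\in\supp\sigma\}=o(1).
\end{equation}

\medskip\noindent\textbf{Step 1: the stopping function.}
A pair $(u,r)\in D(0,3)\times(0,\beta]$ is \emph{bad of the first kind} if $\EE_\sigma(u,r)>\gamma$. It is \emph{bad of the second kind} if $\sigma$ is not $\beta$-regular at $(u,r)$. By \eqref{thin}, the balls in the definition of regularity lie in $B(0,10)$, where $\sigma=\phi_j-\tau$. So pairs of the second kind satisfy
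\begin{equation}\label{second}
\tau(T(u,2r/\beta))\ge\beta r^h/2 .
\end{equation}
By \eqref{thin} and \eqref{second}, all bad pairs have $r=o(1)$. For $v\in W$ define
\[
\rho(v):=\sup\bigl\{(r-\|u-v\|/K)_+:(u,r)\text{ is bad}\bigr\},\qquad\Omega:=\{\rho>0\},
\]
with $\sup\varnothing=0$. The function $\rho$ is $1/K$-Lipschitz, $\sup\rho=o(1)$, and $\Omega\subseteq D(0,4)$. We claim that
\begin{equation}\label{applies}
\text{Lemma \ref{onescale} applies at $(v,r)$ whenever $v\in D(0,3)$ and $\rho(v)<r\le\beta/200$.}
\end{equation}
Indeed, neither $(v,r)$ nor $(v,200r)$ is bad. The support of $\sigma$ meets $T(v,r)$ for $r\ge\beta/400$ by weak convergence, and this passes inductively from $r$ to $r/2$ by Lemma \ref{onescale}(ii).

\medskip\noindent\textbf{Step 2: two coverings of $\Omega$.}
Take a Whitney partition of unity $\{\theta_i\}$ of $\Omega$ associated with the Lipschitz function $\rho$. Thus $\theta_i\ge0$ is smooth and supported in $D(v_i,\rho_i)$, where $\rho_i=\rho(v_i)$. The balls $D(v_i,\rho_i/10)\subseteq\Omega$ are disjoint, and $\|\theta_i(v_i+\delta_{\rho_i}\cdot)\|_{C^N}\le C$.

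Call a bad pair $(u,r)$ \emph{maximal} if $\rho(u)\le2r$. If it is not maximal, there is a bad pair $(u',r')$ with $r'-\|u-u'\|/K>2r$. Then $r'>2r$ and $D(u,Kr)\subseteq D(u',Kr')$. Since the radii are bounded, the balls $D(u,Kr)$ of the maximal pairs cover $\Omega$. By the $5r$-covering lemma there are maximal pairs $(u_l,r_l)$ such that the balls $D(u_l,Kr_l)$ are disjoint and the balls $D(u_l,5Kr_l)$ cover $\Omega$. Note that $\sum_i\rho_i^h+\sum_lr_l^h\le C$.

By \eqref{second} and the same covering lemma, the union of the balls $D(u,2r/\beta)$ over the pairs of the second kind has $\LL$-measure at most $C(\beta)\tau(\PP^n)$. So the indices $l$ of the second kind contribute $o(1)$ to $\sum_lr_l^h$.

\medskip\noindent\textbf{Step 3: the projected mass over $\Omega$.}
Let $\mathcal I$ be the set of the indices $l$ of the first kind with $u_l\in D(0,2)$. For $l\in\mathcal I$, let $\Theta_l$ be the sum of those $\theta_i$ for which $D(v_i,\rho_i)$ meets $D(u_l,21r_l)$. Since $r_l\le\rho(u_l)\le2r_l$, these indices satisfy $r_l/2\le\rho_i\le3r_l$, and their number is bounded. The function $\Theta_l$ equals $1$ on $D(u_l,21r_l)$ and is supported in $D(u_l,30r_l)$. In particular, no $\theta_i$ occurs in two of these sums.

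We fix $A$ so that Lemma \ref{onescale}(iii) can be used for $\Theta_l$ at $(u_l,3r_l)$, and for $\theta_i$ at $(v_i,2\rho_i)$ when $v_i\in D(0,3)$. The hypotheses of the lemma hold there by \eqref{applies}. We have $\EE_\sigma(u_l,3r_l)\ge3^{-2h-p}\gamma$. So, if $\ve$ is small,
\begin{equation}\label{pieces}
\int\Theta_l\,df\ge c\gamma r_l^h,\qquad\int\theta_i\,df\ge-C\ve\gamma\rho_i^h .
\end{equation}
Lemma \ref{onescale}(i) also gives $\int\Theta_l\,d|f|\le Cr_l^h$ and $\int\theta_i\,d|f|\le C\rho_i^h$.

Let $\chi$ be a fixed Lipschitz function on $W$ with $\mathbf 1_{D(0,1)}\le\chi\le\mathbf 1_{D(0,2)}$, and put $X:=\int_\Omega\chi\,d\LL$. We write $\mathbf 1_\Omega$ as the sum of the $\Theta_l$ and of the remaining $\theta_i$. The oscillation of $\chi$ on the support of each term is $o(1)$. Thus \eqref{pieces} gives
\[
\int_\Omega\chi\,df\ge c\gamma\sum_{l\in\mathcal I}\chi(u_l)r_l^h-C\ve\gamma\sum_i\chi(v_i)\rho_i^h-o(1).
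\]
By Step 2, the first sum is at least $cX-o(1)$ and the second is at most $CX+o(1)$. We now fix $\ve$ small, depending only on $n$ and $p$, and conclude that
\begin{equation}\label{Omega}
\int_\Omega\chi\,df\ge c\gamma X-o(1).
\end{equation}

\medskip\noindent\textbf{Step 4: conclusion.}
Let $Z:=D(0,2)\setminus\Omega$ and $v\in Z$. By \eqref{applies}, the compact set $\supp\sigma$ meets $T(v,r)$ for every $r>0$, so it contains a point $z$ with $Pz=v$. For small $r$, regularity gives $P_\#\sigma(D(v,r))\ge\sigma(B(z,r))\ge(1-\beta)r^h$. Differentiating with respect to $\LL$, we get
\begin{equation}\label{Z}
P_\#\sigma\ge(1-\beta)\LL\qquad\text{on }Z.
\end{equation}
On the other hand, $\int\chi\,df=o(1)$ by weak convergence. Together with \eqref{Omega} and \eqref{Z} this yields $c\gamma X\le C\beta+o(1)$. If $\beta$ is small in terms of $\gamma$ and $j$ is large, then $X<1/2$, and so $\LL(Z)\ge1/2$.

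By \eqref{Z}, the compact set $\Gamma:=\supp\sigma\cap P^{-1}(Z)\subseteq E_j$ has positive $\sigma$-measure. Let $z,y\in\Gamma$. If $\|P(z-y)\|<\beta/200$, we apply Lemma \ref{onescale}(i) at $(Pz,r)$, let $r\downarrow\|P(z-y)\|$, and find $\|P^\perp(z-y)\|\le\eta\|P(z-y)\|$. Otherwise the same inequality follows from \eqref{thin}. So $\Gamma$ is an $\eta$-graph over $W$, and it remains only to undo the dilation.
\end{proof}

\section{Proof of Preiss's theorem in every dimension}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{(iii) implies (ii).} By Proposition \ref{standard}(a), $\phi\ll\mathcal H^h$. Fix $\eta>0$. By exhaustion, it suffices to show that every Borel set $A$ of positive measure contains an $\eta$-graph of positive measure. Restrict $\phi$ to a compact subset of $A$ of positive measure on which the density is bounded away from $0$ and $\infty$, and divide by the density. By Proposition \ref{standard}(b), the resulting measure $\phi'$ has density $1$ almost everywhere. Egorov's theorem gives a compact set $E\subseteq A$, with $\phi'(E)>0$, on which the convergence is uniform.

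At $\phi'$-almost every $z_0\in E$ we have $\phi'(B(z_0,r)\setminus E)=o(r^h)$, and by Proposition \ref{standard}(c),(d) the family $\Tan_h(\phi',z_0)$ satisfies the hypotheses of Proposition \ref{marstrand}. So $h\in\{1,\dots,n+2\}$ and $\phi'$ has a tangent $\LL_W$ at $z_0$. Theorem \ref{criterion} provides the graph.

The remaining implications are routine; compare \cite{Mat22,AM1}.

\emph{(ii) implies (iii).} Let $\Gamma$ be an $\eta$-graph over $W\in\Gr(h)$. The map $P$ is bi-Lipschitz on $\Gamma$, so $P_\#(\phi\llcorner\Gamma)=g\LL_W$ for some $g\in L^1_{\rm loc}$. For $z\in\Gamma$ we have
\[
\Gamma\cap T(Pz,r/(1+\eta))\subseteq\Gamma\cap B(z,r)\subseteq T(Pz,r).
\]
Lebesgue's theorem on $W$ and Proposition \ref{standard}(a) give, for $\phi$-almost every $z\in\Gamma$,
\[
0<(1+\eta)^{-h}g(Pz)\le\Theta^h_*(\phi,z)\le\Theta^{h,*}(\phi,z)\le g(Pz)<\infty .
\]
Letting $\eta\to0$ along a sequence proves (iii).

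\emph{(ii) and (iii) imply (i).} For each $i$, almost every $z$ lies on a $1/i$-graph $\Gamma_i$ over some $W_i\in\Gr(h)$, with $\phi(B(z,r)\setminus\Gamma_i)=o(r^h)$. All the tangents at $z$ are then supported in $\{y:\|P^\perp_{W_i}y\|\le\|y\|/i\}$ for every $i$. So they are supported in a cluster point $W$ of the sequence $W_i$. By Proposition \ref{standard}(d) and Lemma \ref{unif}(c), they are multiples of $\LL_W$.

\emph{(i) implies (ii).} Again $\phi\ll\mathcal H^h$. Fix $\eta<1/4$. For $W$ in a countable dense subset of $\Gr(h)$ and $i,j\in\mathbb N$, consider the set of those $z$ such that, for all $r\le1/j$,
\[
\phi(B(z,r))\ge r^h/i,\qquad\phi\bigl(\{y\in B(z,2r):\|P_W^\perp(y-z)\|\ge\eta r\}\bigr)<(\eta r)^h/i .
\]
By (i), these sets cover $\phi$-almost all of $\PP^n$. Let $z,y$ belong to one of them, with $0<r=\|z-y\|\le1/j$. Then $\|P_W^\perp(y-z)\|<2\eta r$, for otherwise $B(y,\eta r)$ would lie in the set appearing in the second inequality. Hence each of these sets is covered by countably many $4\eta$-graphs.
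\end{proof}

\appendix

\section{Proof of Theorem \ref{heis}}\label{sec:heis}

The group $\HH^n$ is $\mathbb C^n\times\R$ with the product
\[
(z,t)(z',t')=\Bigl(z+z',\,t+t'+2\,\mathrm{Im}\sum_jz_j\bar z_j'\Bigr).
\]
The Koranyi distance is $d(y,y')=\|y^{-1}y'\|$, where $\|(z,t)\|=(|z|^4+t^2)^{1/4}$. Left translations and unitary maps of $\mathbb C^n$ are isometries. We endow $\PP^1$ with $\|\cdot\|_4$ and with the Haar measure $\LL$ such that $\LL(B(0,r))=r^3$. For a unit vector $v\in\mathbb C^2$, the map $(x,t)\mapsto(xv,t)$ is an isometry of $\PP^1$ onto the homogeneous subgroup $W_v=\R v\times\R$ of $\HH^2$.

In $\PP^n$, corrugating a plane creates mass. In $\HH^2$ this can be cancelled by making the corrugation turn in the vertical direction. The effect of fast turning on the measure of vertical curves is known; see \cite{Koz,AY}. We use it to tilt a plane without changing its density, and we iterate so that the tangent performs a random walk.

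\subsection{A helicoid with unit density}
For $0<\alpha\le1/2$ put $a=\sin\alpha$ and $b=-1/(2+2\cos\alpha)$, so that $1+2a^2b=\cos\alpha$. For $u=(x,t)\in\PP^1$ define
\[
\vartheta(u)=x+bt,\qquad\Psi_\alpha(u)=\bigl(x,\,ae^{i\vartheta(u)},\,t\bigr)\in\mathbb C^2\times\R .
\]
Let $M_\alpha(\xi,\tau)=(\xi\cos\alpha,\,-2a^2\xi+\tau/\cos\alpha)$. This linear map has determinant $1$.

\begin{lemma}\label{helicoid}
Write $\Psi=\Psi_\alpha$. The following hold for all $u_0,u,\zeta\in\PP^1$ and $r>0$, with absolute constants except in (d).
\begin{itemize}
\item[(a)] $\LL(\{u:d(\Psi(u),\Psi(u_0))\le r\})=(1+O(\alpha))r^3$.
\item[(b)] $|ae^{i\vartheta(u)}-ae^{i\vartheta(u_0)}|\le C\alpha\,d(\Psi(u),\Psi(u_0))$.
\item[(c)] If $\zeta=(\xi,\tau)$, $\|\zeta\|\le1$ and $v'=(\cos\alpha,\,ie^{i\vartheta(u_0)}\sin\alpha)$, then
\[
d\bigl(\Psi(u_0+M_\alpha\zeta),\,\Psi(u_0)\cdot(\xi v',\tau)\bigr)\le C\|\zeta\|^{3/2}.
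\]
\item[(d)] $d(\Psi(u_0+M_\alpha\zeta),\Psi(u_0))\ge\frac12\min\{\|\zeta\|,c_\alpha\}$ for some $c_\alpha\in(0,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $u=(x,t)$, with $\vartheta=\vartheta(u)$ and $t'=t+2a^2\sin\vartheta$, we have
\begin{equation}\label{incr}
\Psi(u_0)^{-1}\Psi(u_0+u)=\bigl(x,\ ae^{i\vartheta(u_0)}(e^{i\vartheta}-1),\ t'\bigr).
\end{equation}
The map $\Xi(u)=(x,t')$ is a diffeomorphism of the plane with Jacobian $1+2a^2b\cos\vartheta=1+O(\alpha^2)$. From $\vartheta=x+bt'-2a^2b\sin\vartheta$ we get $|\vartheta|\le2(|x|+|t'|)$, and so $|e^{i\vartheta}-1|\le\min\{2,|\vartheta|\}\le C\|\Xi(u)\|$. Thus the norm of \eqref{incr} lies between $\|\Xi(u)\|$ and $(1+C\alpha)\|\Xi(u)\|$. This proves (a) and (b).

If $u=M_\alpha\zeta$, then $\vartheta=\xi+b\tau/\cos\alpha$ and $t+2a^2\vartheta=\tau$. So \eqref{incr} equals $(\xi v'+O(\|\zeta\|^2),\,\tau+O(\|\zeta\|^3))$, which gives (c). Item (d) follows from (c) for small $\zeta$. For the other values it holds because $\Xi\circ M_\alpha$ is a homeomorphism of the plane which fixes $0$.
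\end{proof}

\subsection{The iteration}
Let $\alpha_j=(j+4)^{-1/2}$ and $\ve_j=2^{-j}\ve_0$, where $\ve_0$ is a small absolute constant. We choose below scales $1=\ell_0>\lambda_0>\ell_1>\lambda_1>\cdots$, and we put $R_j=[0,\ell_j)\times[0,\ell_j^2)$.

A \emph{cell} of generation $j$ will be a parallelogram $Q\subseteq R_0$. It comes with an area-preserving affine bijection $\beta_Q\colon Q\to R_j$ and with an isometry $g_Q$ of $\HH^2$, which is a unitary map $U_Q$ followed by a left translation. We set
\[
v_Q=U_Qe_1,\qquad\iota_Q(x,t)=g_Q(x,0,t),\qquad H_Q=g_Q\circ\delta_{\lambda_j}\circ\Psi_{\alpha_j}\circ\delta_{1/\lambda_j}.
\]
The map $\iota_Q$ is an isometric embedding of $\PP^1$, and $d(H_Q,\iota_Q)\le\lambda_j$ everywhere. The only cell of generation $0$ is $R_0$, with the identity maps.

Let $M_j=\delta_{\lambda_j}M_{\alpha_j}\delta_{1/\lambda_j}$, and tile the plane by lattice translates $u_0+M_j(R_{j+1})$. The children of a cell $Q$ of generation $j$ are the preimages $Q'$ under $\beta_Q$ of the tiles contained in $R_j$. We put $\beta_{Q'}=M_j^{-1}(\beta_Q-u_0)$. By Lemma \ref{helicoid}(c), we can choose $g_{Q'}$ so that
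\begin{gather*}
v_{Q'}=\cos\alpha_j\,v_Q+ie^{i\vartheta(\delta_{1/\lambda_j}u_0)}\sin\alpha_j\,U_Qe_2,\\
d(H_Q\circ\beta_Q,\ \iota_{Q'}\circ\beta_{Q'})\le C\lambda_j^{-1/2}\ell_{j+1}^{3/2}\qquad\text{on }Q'.
\end{gather*}
We take first $\lambda_j$ and then $\ell_{j+1}$ so small that
\begin{equation}\label{scales}
\lambda_j\le\tfrac12\ve_j^2\ell_j,\qquad C\lambda_j^{-1/2}\ell_{j+1}^{3/2}\le\tfrac12\ve_{j+1}^2\ell_{j+1},\qquad\ell_{j+1}\le\tfrac12c_{\alpha_j}\lambda_j,
\end{equation}
that the children cover all but a fraction $\ve_j$ of $Q$, and that
\begin{equation}\label{drift}
\Bigl|\sum_{Q'}\frac{\LL(Q')}{\LL(Q)}\,v_{Q'}-\cos\alpha_j\,v_Q\Bigr|\le\ve_j .
\end{equation}
The last condition can be met because the mean of $e^{i\vartheta(\delta_{1/\lambda}u)}$ over $R_j$ tends to $0$ with $\lambda$, and the sum in \eqref{drift} is a Riemann sum as $\ell_{j+1}\to0$.

Define $F_j\colon R_0\to\HH^2$ by $F_j=H_Q\circ\beta_Q$ on each cell $Q$ of generation $j$, and by $F_j=F_{j-1}$ elsewhere. By \eqref{scales}, $d(F_{j+1},F_j)\le\ve_{j+1}^2\ell_{j+1}$. So the maps $F_j$ converge uniformly to a Borel map $F$, and
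\begin{equation}\label{conv}
d(F,F_j)\le2\ve_{j+1}^2\ell_{j+1}.
\end{equation}
Let $\mu=F_\#(\LL\llcorner R_0)$.

\subsection{Density and tangents}
Call $\omega\in R_0$ \emph{interior} if, for every $j$, it lies in a cell $Q_j$ of generation $j$ and $B(\beta_{Q_j}\omega,\ve_j\ell_j)\subseteq R_j$. The other points have measure at most $C\sum_j\ve_j$. So the interior points have positive measure if $\ve_0$ is small. Fix one of them, and write $v_j=v_{Q_j}$. We claim that
\begin{equation}\label{sep}
d(F\omega,F\omega')\ge\ve_j\ell_j/4\qquad\text{for all }\omega'\in R_0\setminus Q_j .
\end{equation}
Let $i\le j$ be the first index with $\omega'\notin Q_i$, and let $Q=Q_{i-1}$. Then $\beta_Q\omega'=\beta_Q\omega+M_{i-1}\zeta$ with $\|\zeta\|\ge\ve_i\ell_i$. Lemma \ref{helicoid}(d) and \eqref{scales} give $d(F_{i-1}\omega,F_{i-1}\omega')\ge\ve_i\ell_i/2$, and \eqref{sep} follows from \eqref{conv}.

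Now let $\ve_{j+1}\ell_{j+1}/5\le r\le\ve_j\ell_j/5$ and $Q=Q_j$. By \eqref{sep}, $F^{-1}(B(F\omega,r))\subseteq Q$. By \eqref{conv}, $d(F,H_Q\circ\beta_Q)\le5\ve_jr$ on $Q$. Moreover
\[
H_Q^{-1}\bigl(B(H_Q\beta_Q\omega,2r)\bigr)\subseteq B(\beta_Q\omega,2r+2\lambda_j)\subseteq R_j .
\]
Lemma \ref{helicoid}(a) therefore yields $\mu(B(F\omega,r))=(1+O(\alpha_j))r^3$. By Lemma \ref{helicoid}(b), for every $y\in F(R_0)\cap B(F\omega,r)$ the $\mathbb C^2$-component of $(F\omega)^{-1}y$ lies within distance $C\alpha_jr$ of the line $\R v_j$.

These ranges of $r$ cover all small scales. Hence $\mu$ has $3$-density $1$ at $F\omega$, and each tangent at $F\omega$ is supported in $W_v$ for some cluster point $v$ of $(v_j)$. Conversely, for each such $v$ the subgroup $W_v$ supports a tangent.

\subsection{The tangent is not unique}
Regard $R_0$ as a probability space, with the filtration $\mathscr F_j$ generated by the cells of generation at most $j$. Let $v_j=v_Q$ on each cell $Q$ of generation $j$, and $v_j=0$ elsewhere. By \eqref{drift}, for $l>j$,
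\[
\bigl|\mathbb E[v_l\,|\,\mathscr F_j]\bigr|\le\prod_{i=j}^{l-1}\cos\alpha_i+2\ve_j .
\]
The product tends to $0$ as $l\to\infty$, because $\sum_i\alpha_i^2=\infty$. Let $S$ be the event that $v_l$ converges to a unit vector $v_\infty$. Then
\[
\bigl|\mathbb E[v_\infty\mathbf 1_S\,|\,\mathscr F_j]\bigr|=\lim_{l\to\infty}\bigl|\mathbb E[v_l\mathbf 1_S\,|\,\mathscr F_j]\bigr|\le2\ve_j+\mathbb E[1-\mathbf 1_S\,|\,\mathscr F_j].
\]
As $j\to\infty$, martingale convergence turns this into $1\le0$ almost everywhere on $S$. So $S$ is null. At an interior point $|v_{j+1}-v_j|\le\alpha_j\to0$, hence the cluster set of $(v_j)$ is connected. At almost every interior point it is therefore infinite.

By Lusin's theorem there is a compact set $E$ of such points, with $\LL(E)>0$, on which $F$ is continuous. Let $\phi=\mu\llcorner F(E)\neq0$. By Proposition \ref{standard}(a), at $\phi$-almost every point $\phi$ has the same density and the same tangents as $\mu$. These tangents are $3$-uniform by Proposition \ref{standard}(d). By Lemma \ref{unif}(c), applied in $W_v\cong\PP^1$, they are exactly the measures $\LL_{W_v}$ with $v$ a cluster point of $(v_j)$. This proves the theorem for $n=2$ and $h=3$.

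In general $h-3\le n-2$. So $\HH^n$ contains the direct product $\HH^2\times\R^{h-3}$ as a homogeneous subgroup, where the second factor consists of the real parts of $z_3,\dots,z_{h-1}$. Consider the product of $\phi$ and of the Lebesgue measure of $\R^{h-3}$. At almost every point its blowups are precompact, and their limits are the products of the above measures $\LL_{W_v}$ with the Lebesgue measure. These are Haar measures of infinitely many distinct homogeneous subgroups of dimension $h$. They all give the same mass to the unit ball, and no mass to its boundary. So the $h$-density exists and is constant, and it equals $1$ after a normalisation. The last assertion of the theorem follows from Proposition \ref{standard}(b). \qed

\begin{thebibliography}{99}

\bibitem{AM1} G.~Antonelli and A.~Merlo, \emph{On rectifiable measures in Carnot groups: existence of density}, J. Geom. Anal. 32 (2022); arXiv:2009.13941.

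\bibitem{AM2} G.~Antonelli and A.~Merlo, \emph{On rectifiable measures in Carnot groups: Marstrand--Mattila rectifiability criterion}, J. Funct. Anal. 283 (2022); arXiv:2202.12741.

\bibitem{AY} G.~Antonelli and R.~Young, \emph{Vertical curves and vertical fibers in the Heisenberg group}, preprint (2024).

\bibitem{Bony} J.-M.~Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969), 277--304.

\bibitem{CMT} V.~Chousionis, V.~Magnani and J.~T.~Tyson, \emph{On uniform measures in the Heisenberg group}, Adv. Math. 363 (2020); arXiv:1808.01130.

\bibitem{CT} V.~Chousionis and J.~T.~Tyson, \emph{Marstrand's density theorem in the Heisenberg group}, Bull. Lond. Math. Soc. 47 (2015), 771--788.

\bibitem{DS} G.~David and S.~Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

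\bibitem{DeL} C.~De Lellis, \emph{Rectifiable sets, densities and tangent measures}, Eur. Math. Soc., 2008.

\bibitem{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{HKST} J.~Heinonen, P.~Koskela, N.~Shanmugalingam and J.~T.~Tyson, \emph{Sobolev spaces on metric measure spaces}, Cambridge Univ. Press, 2015.

\bibitem{Koz} A.~Kozhevnikov, \emph{Roughness of level sets of differentiable maps on Heisenberg group}, preprint (2011).

\bibitem{Mat95} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem{Mat05} P.~Mattila, \emph{Measures with unique tangent measures in metric groups}, Math. Scand. 97 (2005), 298--308.

\bibitem{Mat22} P.~Mattila, \emph{Parabolic rectifiability, tangent planes and tangent measures}, Ann. Fenn. Math. 47 (2022), 855--884.

\bibitem{Mat26} P.~Mattila, \emph{Parabolic rectifiable and fractal sets}, arXiv:2612.14680.

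\bibitem{Mer22} A.~Merlo, \emph{Geometry of $1$-codimensional measures in Heisenberg groups}, Invent. Math. 227 (2022), 27--148.

\bibitem{Mer23} A.~Merlo, \emph{Marstrand--Mattila rectifiability criterion for $1$-codimensional measures in Carnot groups}, Anal. PDE 16 (2023), 927--996.

\bibitem{MMP} A.~Merlo, M.~Mourgoglou and C.~Puliatti, \emph{On the density problem in the parabolic space}, Mem. Amer. Math. Soc. 320 (2026), no.~1630. Numbering follows arXiv:2211.04222.

\bibitem{Pig} A.~Pigati, \emph{Gaussian rigidity and width of measures, with an application to Preiss's theorem}, arXiv:2610.20385.

\bibitem{Pre} D.~Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987), 537--643.

\end{thebibliography}

\end{document}
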